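\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{theo}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\gll}{\mathfrak{gl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\Ham}{\mathfrak{H}}
\newcommand{\W}{\mathfrak{W}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\Hr}{\overline{H}}
\newcommand{\DD}{\mathcal{D}}
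\newcommand{\pol}{\operatorname{pol}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Supersymmetries of triply graded Khovanov--Rozansky homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the reduced HOMFLYPT homology of any knot is a representation of the Lie superalgebra of polynomial Hamiltonian vector fields on $\CC^{2|2}$ vanishing at the origin. The action includes new operators which raise the Hochschild degree and make each diagonal an $\osp(2|2)$-module. We deduce constraints on the superpolynomial of an arbitrary knot and on its $\sll_1$ spectral sequence.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Several kinds of operators are known to act on HOMFLYPT homology \cite{KR08,Kho07}. Khovanov and Rozansky \cite{KR16} let vector fields on the line act through Soergel bimodules. Qi, Robert, Sussan and Wagner \cite{QRSW} carried this idea over to equivariant $\gll_N$-homology, where they obtained an action of $\sll_2$, later extended to the Witt algebra by Gu\'erin and Roz \cite{GR}. A second $\sll_2$, which changes the homological degree, comes from the tautological classes of Gorsky, Hogancamp and Mellit \cite{GHM}. It accounts for the $q\leftrightarrow q^{-1}$ symmetry conjectured by Dunfield, Gukov and Rasmussen \cite{DGR} and first proved by Oblomkov and Rozansky \cite{OR}. Finally, there are Rasmussen's differentials $d_N$ \cite{Ras}.

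It has not been clear how these structures fit together. The two copies of $\sll_2$ appear to be of different natures, as remarked in \cite{QRSW}. Chandler and Gorsky \cite{CG} studied the operators generated by the second $\sll_2$ and the $d_N$, and whether these square to zero is listed as unknown in \cite{Pop}. Gorsky and Mellit \cite{GM} showed that Hamiltonian vector fields on the plane act on the homology of $(n,n+1)$ torus knots, and conjectured that this is a general phenomenon. All the operators just mentioned preserve or lower the $a$-degree.

We construct operators which raise the $a$-degree, and show that with them the picture closes up into a single Lie superalgebra. Lie superalgebras were previously found to act on odd Khovanov homology \cite{GW,ES}. A hint of supersymmetry in the present setting is the match between the homology of $(n,n+1)$ torus knots and diagonal superspace coinvariants \cite{GLM}.

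Let $x,y$ be even and $\theta,\eta$ odd variables, with Poisson bracket $\{y,x\}=\{\eta,\theta\}=1$. Let $\Ham$ be the Lie superalgebra of polynomials in these variables without constant or linear terms. Its quadratic part is $\osp(2|2)\cong\sll(2|1)$. We write $\Hr(K)$ for the reduced HOMFLYPT homology of a knot $K$ over $\CC$, graded as in \cite{DGR}. Our results are as follows.

\begin{theo}
\leavevmode
\begin{itemize}
\item For every knot $K$, the homology $\Hr(K)$ is a representation of $\Ham$, whose isomorphism class is an invariant of $K$.
\item The Hamiltonians $x^N\eta$ and $y\eta$ act by Rasmussen's differentials $d_N$ and $d_{-1}$. The Hamiltonians $x^Ny-Nx^{N-1}\theta\eta$ give the Witt action, and $x^2,xy,y^2$ give an $\sll_2$ which changes the homological degree. The Hamiltonians $f(x,y)\theta$ raise the $a$-degree.
\item Each diagonal of $\Hr(K)$ is an $\osp(2|2)$-module. As a result, the superpolynomial of any knot is a sum of homologically shifted superpolynomials of two-strand torus knots and of $\sll_2$-strings of squares.
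\item The differential $d_1$ is exact away from the line $a+q=0$. If $K$ is the closure of a positive braid, its homology is one-dimensional.
\item The differential $d_N$ vanishes if and only if the Witt generator $L_{N-1}$ acts by zero.
\end{itemize}
\end{theo}

The construction starts from the fact that the Hochschild cohomology of $\CC[x_1,\dots,x_n]$ is the ring of functions of $n$ points of $\CC^{1|1}$. We prove that \emph{all} vector fields on $\CC^{1|1}$ act on the Hochschild cohomology of Soergel bimodules, and not only those coming from the line. The field $\theta\partial_x$ is then a homotopy for $d_1$, and its bracket with $d_{-1}$ is the lowering operator of the second $\sll_2$. In particular we do not use the hard Lefschetz theorem of \cite{GHM}.

The action restricts to one of Hamiltonian vector fields on the plane, as predicted in \cite{GM}. It also contains a family of anticommuting differentials $d_N$, $N\in\ZZ$, with the degrees prescribed in \cite{DGR}. We do not compare the action of $x^k$ with the tautological classes of \cite{GHM}, and we do not treat $y$-ified homology of links. We also leave open whether the $\sll_1$ spectral sequence can have higher differentials on the line $a+q=0$.

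\subsection{Outline}
Section \ref{sec:lie} reduces the construction of an $\Ham$-action to an action of vector fields on $\CC^{1|1}$, two further operators, and four relations. The vector fields are made to act on Soergel bimodules in Section \ref{sec:bimod}, and on knot homology in Section \ref{sec:homology}. The relations are proved in Sections \ref{sec:homology}--\ref{sec:last}, where the main theorem is completed. Section \ref{sec:special} restricts the action to subalgebras to obtain the applications, and Section \ref{sec:ex} gives examples.

\subsection{Conventions}
The ground field is $\CC$. Brackets are supercommutators and the Koszul sign rule is in force. Put $R=\CC[x_1,\dots,x_n]$, let $Q$ be its field of fractions, and let $\Lambda$ be the exterior algebra on $\theta_1,\dots,\theta_n$. The \emph{root} of a transposition $t=(i\,j)$, $i<j$, is $\alpha_t=x_i-x_j$. Bimodules are localized with respect to the left action of $R$.

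We set
\[
A=a^2t^2,\qquad X=q^2t,\qquad [k]=\frac{X^k-X^{-k}}{X-X^{-1}},\qquad \square=A+X+X^{-1}+A^{-1},
\]
and for $k\ge0$,
\[
Z_{\pm k}=A^{\pm k}[k+1]+A^{\pm(k+1)}[k].
\]
The superpolynomial of a knot is the Poincar\'e polynomial of $\Hr$. It equals $t^{-k}Z_k$ for the torus knot $T(2,2k+1)$, and $t^kZ_{-k}$ for its mirror image. A \emph{diagonal} of $\Hr(K)$ is the sum of the graded pieces on which $t-a-q/2$ takes a given value.

Braids run upward, and the left action of $R$ is attached to the bottom.

\section{Lie theoretic background}\label{sec:lie}

Let $P_k$ be the space of homogeneous polynomials of degree $k$ in $x,y,\theta,\eta$, so that $\Ham=\bigoplus_{k\ge2}P_k$. Let $V_k\subset P_k$ consist of the polynomials in $x,y$. Then $V_2\cong\sll_2$, and $V_k$ is its simple module of highest weight $k$. For $f,g\in\CC[x,y]$ one has
\begin{equation}\label{eq:poisson}
\{f\eta,g\theta\}=fg-\{f,g\}\theta\eta,\qquad \{f\eta,g\theta\eta\}=fg\eta .
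\end{equation}
\emph{Weights} are pairs of eigenvalues of $\bh=xy$ and $\bz=\theta\eta$. In a character, the weight $(i,j)$ is recorded by $X^iA^j$.

Let $K(k,j)$ be the $P_2$-module induced from $V_k$, on which $\bz$ acts by $j$ and $V_1\eta$ by zero. This \emph{Kac module} has character $A^{j+1}[k+1]\,\square$. We use the classification of \cite{SNR}. Every finite-dimensional simple $P_2$-module is a quotient of a Kac module. The module $K(k,j)$ is simple unless $j=k$ or $j=-k-2$. In these two cases its simple quotient has character $Z_k$ and $Z_{-k-1}$ respectively.

\begin{lem}\label{lem:kac}
For $N\ge1$, the space $P_{N+1}$ is generated from $V_N\eta$ by brackets with $V_1\theta$, and from $V_N\theta$ by brackets with $V_1\eta$. It is isomorphic to the simple module $K(N,-1)$. The Lie superalgebra $\Ham$ is generated by $P_2$ and $P_3$.
\end{lem}

\begin{proof}
We have $P_{N+1}=V_N\eta\oplus V_{N+1}\oplus V_{N-1}\theta\eta\oplus V_N\theta$. By \eqref{eq:poisson}, the bracket maps $V_1\theta\otimes V_N\eta$ onto the two middle summands. It also maps $V_1\theta\otimes V_{N+1}$ onto the last one. The roles of $\theta$ and $\eta$ can be exchanged. Hence $P_{N+1}$ is a quotient of $K(N,-1)$, and both have dimension $4(N+1)$. The last claim follows from $\{x^N\eta,x\theta\eta\}=x^{N+1}\eta$.
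\end{proof}

\begin{dfn}
Let $\W$ be the Lie superalgebra of derivations of $\CC[x,\theta]$, and let $\W_+$ be the subalgebra preserving the ideal $(x,\theta)$. For $N\ge1$ and $g\in\CC[x]$, put
\begin{gather*}
d_N=x^N\partial_\theta,\qquad L_{N-1}=x^N\partial_x-Nx^{N-1}\theta\partial_\theta,\\
J_g=g\theta\partial_\theta,\qquad \bb_g=g\theta\partial_x,\qquad \bb=\theta\partial_x .
\end{gather*}
We embed $\W_+$ in $\Ham$ by replacing $\partial_x$ with $y$ and $\partial_\theta$ with $\eta$.
\end{dfn}

\begin{prop}\label{prop:recog}
Let $U$ be a finite-dimensional $\W_+$-module. Let $\bF$ be an even operator on $U$ of weight $(2,0)$, and $d_{-1}$ an odd operator of weight $(-1,-1)$. Assume the following for all $N\ge1$ and $f,g\in x\CC[x]$.
\begin{itemize}
\item[(R1)] $[d_{-1},d_N]=[d_{-1},L_{N-1}]=0$.
\item[(R2)] $[\bF,d_N]=[\bF,J_g]=[\bF,[\bF,\bb]]=[\bb,[\bb_g,\bF]]=0$.
\item[(R3)] $[\bF,d_{-1}]=d_1$ and $[d_{-1},[\bF,\bb]]=\bh-\bz$.
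\item[(R4)] $[J_f,[J_g,[\bb,d_{-1}]]]=0$.
\end{itemize}
Then the action extends to a representation $\rho$ of $\Ham$ with $\rho(y\eta)=d_{-1}$ and $\rho(-x^2/2)=\bF$. This representation is determined by the action of $\W_+$ and by $d_{-1}$.
\end{prop}

\begin{proof}
Wherever $\rho$ has been defined, put $\Omega(u,v)=[\rho(u),\rho(v)]-\rho(\{u,v\})$.

\emph{Step 1: the action of $P_2$.} Set $\bb'=[\bF,\bb]$ and $\bE=\frac12[d_{-1},\bb]$. In $\W_+$ we have $[d_1,\bb]=\bh+\bz$, so (R3) gives
\[
[\bF,\bE]=\tfrac12[d_1,\bb]+\tfrac12[d_{-1},\bb']=\bh .
\]
Thus $(\bF,\bh,\bE)$ is an $\sll_2$-triple. In particular $\bF$ is determined by $\bh$ and $\bE$. The operators $d_{-1}$ and $\bb$ have $\bh$-weight $-1$ and are killed by $(\ad\bF)^2$, so each generates a quotient of $V_1$. Setting $\rho(y^2/2)=\bE$ and $\rho(x\theta)=\bb'$ therefore completes the definition of a map $\rho$ on $P_2$, equivariant for $V_2\oplus\CC\bz$.

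As an $\sll_2$-module, the symmetric square of the odd part of $P_2$ is generated by $x\eta\cdot x\eta$, $y\theta\cdot y\theta$ and $x\eta\cdot y\theta$. These involve only elements of $\W_+$, so $\Omega$ vanishes on them. Hence $\rho$ is a representation of $P_2$.

\emph{Step 2: the definition of $\rho$.} By (R1) and (R2), the operator $d_N$ commutes with $\bF$, $d_1$ and $d_{-1}$. It has weight $(N,-1)$. By Lemma \ref{lem:kac} there is a unique $P_2$-equivariant map $\rho$ on $P_{N+1}$ with $\rho(x^N\eta)=d_N$. This proves uniqueness. The map $\Omega$ is now $P_2$-equivariant and vanishes on $P_2\otimes\Ham$.

\emph{Step 3: $\rho$ extends the action of $\W_+$.} Let $N\ge2$, $g=x^{N-1}$ and $u=\rho(g\theta\eta)-J_g$. The space $\W_+\cap P_{N+1}$ is spanned by $d_N$, $J_g$ and their brackets with $\bb$, so it suffices to show that $u=0$.

The operator $u$ commutes with $d_1$, because $[d_1,J_g]=d_N$. It commutes with $\bF$ by (R2). It commutes with $d_{-1}$ by (R1), because $L_{N-1}=[d_N,\bb]-2NJ_g$ and $\{y\eta,L_{N-1}\}=0$. Moreover $[\bb,[\bb',u]]=0$. Indeed, $P_{N+1}$ has no vector of $\bz$-weight $2$, while $[\bb',J_g]=[\bb_g,\bF]$ commutes with $\bb$ by (R2).

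Apply $\ad d_1$ to the last equation. Since $[d_1,\bb]=\bh+\bz$ and $[d_1,\bb']=-2\bF$, we get $(N+1)[\bb',u]=0$. Applying $\ad d_{-1}$ then gives $(N-1)u=0$.

\emph{Step 4: $\Omega=0$.} Fix $k\ge2$. By Step 3, $\Omega$ vanishes on $\W_+\otimes\W_+$. The vector $x\otimes x^{k-1}y$ generates $V_1\otimes V_k$ under $\sll_2$, so $\Omega(V_1\theta\eta,V_k\theta)=0$. Act by $x\eta$ on $\Omega(y\theta\eta,x^{k-1}y\theta)=0$, act by $y\eta$ on $\Omega(y\theta\eta,x^k\theta)=0$, and subtract. By \eqref{eq:poisson} we obtain
\[
\Omega(xy\eta,x^{k-1}y\theta)-\Omega(y^2\eta,x^k\theta)=-(k+1)\,\Omega(y\theta\eta,x^{k-1}\theta\eta).
\]
The right side vanishes by (R4), since $\rho(y\theta\eta)=[\bE,J_x]$ and $\{y\theta\eta,x^{k-1}\theta\eta\}=0$.

We also have $\Omega(x^2\eta,x^{k-1}y\theta)=0$. In $V_2\otimes V_k=V_{k+2}\oplus V_k\oplus V_{k-2}$, the vector $x^2\otimes x^{k-1}y$ generates the first two summands. The projection $f\otimes g\mapsto f_{xx}g_{yy}-2f_{xy}g_{xy}+f_{yy}g_{xx}$ to the third summand sends $xy\otimes x^{k-1}y-y^2\otimes x^k$ to $-2(k^2-1)x^{k-2}\neq0$. Hence $\Omega(V_2\eta,V_k\theta)=0$.

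Acting by $V_1\eta$, which kills $V_2\eta$, gives $\Omega(V_2\eta,P_{k+1})=0$. Acting next by $V_1\theta$ gives $\Omega(P_3,P_{k+1})=0$. By the Jacobi identity, the elements $u$ with $\Omega(u,\Ham)=0$ form a subalgebra. It contains $P_2$ and $P_3$, so it equals $\Ham$.
\end{proof}

\section{\texorpdfstring{$\W$}{W}-action on Soergel bimodules}\label{sec:bimod}

\subsection{Galleries and lattices}
We describe bimodules by their localizations, as in \cite{Soe}.

\begin{dfn}
Let $G$ be a finite set of \emph{galleries}, each with an \emph{endpoint} in $S_n$. A gallery is \emph{closed} if its endpoint is $1$. Let $x_i'$ act on $Q^G$ by multiplying the coordinate of a gallery with endpoint $w$ by $x_{w(i)}$. A \emph{lattice} is a free $R$-submodule of $Q^G$ of full rank which is stable under the $x_i'$. It is a bimodule, with right action given by the $x_i'$. Lattices over a localization $R_\pp$ are defined in the same way.
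\end{dfn}

Let $R_w$ be the lattice $R$ with one gallery, of endpoint $w$. For a transposition $t$, put
\[
B_t=\{(f_1,f_t)\in R^2: f_1\equiv f_t \bmod \alpha_t\}\cong R\otimes_{R^t}R,\qquad B_t^-=\alpha_t^{-1}B_t .
\]
The two galleries have endpoints $1$ and $t$, and are called \emph{uncrossed} and \emph{crossed}. A tensor product of lattices is a lattice whose galleries are tuples of galleries. A \emph{Bott--Samelson lattice} is a tensor product of lattices $B_s$ and $B_s^-$ for simple transpositions $s$.

For a prime $\pp\subset R$, let $S_\pp$ be the group generated by the transpositions whose roots lie in $\pp$.

\begin{lem}\label{lem:local}
Let $M$ be a Bott--Samelson lattice.
\begin{enumerate}
\item $M_\pp$ is isomorphic to a direct sum of bimodules $N_\pp\otimes R_u$. Here $N$ is a tensor product of bimodules $B_t$ for simple reflections $t$ of $S_\pp$, and either $u=1$ or $u\notin S_\pp$.
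\item Let $\qq$ have height one. If $\qq$ contains no root, then $M_\qq=R_\qq^G$. If $\qq=(\alpha_t)$, then a constant change of basis, respecting endpoints, turns $M_\qq$ into a direct sum of localizations of lattices $R_u$ and $\alpha_t^kB_t\otimes R_u$ with $k\in\ZZ$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that there are no factors $B_s^-$. We argue by induction on the number of factors, with the extra claim that $u^{-1}$ keeps the positive roots of $S_\pp$ positive. We have $R_u\otimes B_s=B_t\otimes R_u$ with $t=usu^{-1}$. If $t\in S_\pp$, it is simple in $S_\pp$ by the extra claim. Otherwise the product of the $S_\p$-conjugates of $\alpha_t$ is an invariant not lying in $\pp$. Then $\alpha_t$ acts invertibly on the right of $N_\pp$, and the lattice splits as $N_\pp\otimes R_u\oplus N_\pp\otimes R_{us}$. The extra claim holds for $us$. This proves (1), with summands given by subsets of galleries.

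For (2), note that $B_t^{\otimes k}=R[z_1,\dots,z_k]/(z_i^2-\alpha_t^2)$, where $z_i=\pm\alpha_t$ on each gallery. For $k\ge1$, this ring is the direct sum of the products of $R\oplus Rz_k=B_t$ with the squarefree monomials in $z_1,\dots,z_{k-1}$. Replacing a factor $B_s$ by $B_s^-$ multiplies each summand $B_t^{\otimes k}\otimes R_u$ by a unit or, only if $k\ge1$, by the inverse of one of $\pm\alpha_t,\pm z_1,\dots,\pm z_{k-1}$. This preserves the stated form.
\end{proof}

\subsection{The action}
For lattices $M,M'$, consider the complex
\[
\sK(M,M')=\Hom_R(M,M')\otimes\Lambda[\theta_1',\dots,\theta_n'],\qquad
\delta\phi=\sum_i\theta_i'(x_i'\phi-\phi x_i'),
\]
where $\Hom_R$ denotes maps of left modules. Its cohomology $\sE(M,M')$ is the space of bimodule extensions, graded by the $\theta$-degree. We abbreviate $\sK(M)=\sK(R,M)$, and write $\sH(M)=\sE(R,M)$ for the Hochschild cohomology.

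For a Bott--Samelson bimodule, $\sH(M)$ is a free $R$-module; see \cite[Section 4]{Ras} or \cite{WW}. Since $B_s$ is self-adjoint, $\sE(M,M')$ is also free for Bott--Samelson bimodules.

Over $Q$, elements of $\sK(M,M')$ are matrices indexed by galleries. Call an entry \emph{balanced} if its two galleries have the same endpoint. The differential $\delta$ acts entrywise. It is zero on balanced entries and acyclic on the others. Thus $\sE(M,M')_Q$ is the space of matrices with only balanced entries, and the class of a cocycle is its balanced part.

On a balanced entry with endpoint $w$, write $\theta_i'=\theta_{w(i)}$. The entry is then an element of $Q\otimes\Lambda$. The Lie superalgebra $\W$ acts on this ring diagonally, through the pairs $(x_i,\theta_i)$. We let it act entrywise on $\sE(M,M')_Q$. This action satisfies the Leibniz rule for composition.

\begin{prop}\label{prop:action}
For Bott--Samelson lattices, $\W$ preserves $\sE(M,M')\subset\sE(M,M')_Q$.
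\end{prop}

\begin{proof}
As in the proof of polynomiality of foam evaluation \cite{RW}, we work with one root at a time. A free module is the intersection of its localizations at primes of height one, so it suffices to treat one such prime $\qq$. This is immediate if $\qq$ contains no root.

To ease notation, let $\qq=(\alpha)$ with $\alpha=x_1-x_2$, and let $t=(1\,2)$. Put
\[
O=R_\qq\otimes\Lambda,\qquad \gamma=\frac{\theta_1-\theta_2}{x_1-x_2},\qquad O'=O+O\gamma .
\]
Between the lattices $R$ and $B_t$, the differential $\delta$ is a multiple of $\theta_1'-\theta_2'$. So, over the exterior algebra on $\theta_1+\theta_2,\theta_3,\dots,\theta_n$, the space $\sE$ is spanned by the bimodule maps and by $\theta_1'-\theta_2'$ times the balanced parts of the left module maps. The lattice $B_t$ has basis $(1,1),(\alpha,0)$, and its dual has basis $(1,0),\alpha^{-1}(1,-1)$. Locally at $\qq$ this gives (compare \cite{Mak})
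\begin{equation}\label{eq:rankone}
\begin{gathered}
\sE(R,R)=O,\qquad \sE(B_t,R)=O',\qquad \sE(R,B_t)=\alpha O',\\
\sE(B_t,B_t)=\{(f_1,f_t)\in O'\times O': f_1-f_t\in\alpha O'\}.
\end{gathered}
\end{equation}

For any polynomial $G$, the difference $G(x_1,\theta_1)-G(x_2,\theta_2)$ lies in $\alpha O'$. Hence $L(\alpha)$ and $L(\theta_1-\theta_2)$ lie in $\alpha O'$ for all $L\in\W$. It follows that $L(\gamma)\in O'$ and $L(\alpha^k)\in\alpha^kO'$ for all $k\in\ZZ$. So $\W$ preserves $O$, and it preserves the product of any power of $\alpha$ with any of the other three spaces in \eqref{eq:rankone}. Since $\W$ commutes with $S_n$, Lemma \ref{lem:local}(2) finishes the proof.
\end{proof}

Call a lattice over $R_\pp$ \emph{admissible} if it is isomorphic to a direct summand of a localized Bott--Samelson lattice and satisfies Lemma \ref{lem:local}(2) for all $\qq\subset\pp$. The proof of Proposition \ref{prop:action} applies verbatim to admissible lattices.

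\section{Knot homology, definition and invariance}\label{sec:homology}

\subsection{Knot homology}
To a braid word $\beta$ on $n$ strands, assign the tensor product $T$ of the Rouquier complexes \cite{Rou}
\[
\sigma_s\mapsto\bigl[B_s\xrightarrow{\,(f_1,f_s)\mapsto f_1\,}R\bigr],\qquad
\sigma_s^{-1}\mapsto\bigl[R\xrightarrow{\,f\mapsto(f,0)\,}B_s^-\bigr],
\]
with $R$ in degree zero. We call the cohomological degree of $T$ the \emph{cube degree}, and denote its differential by $d_v$. Parity is the sum of the cube degree and the $\theta$-degree. The homology $H(\beta)$ of $(\sH(T),d_v)$ is the unreduced HOMFLYPT homology \cite{Kho07}.

The matrix of $d_v$ is constant. Therefore $\W$ acts on $\sH(T)$ by chain maps, and so it acts on $H(\beta)$ for every braid.

Filtering $(\sK(T),\delta+d_v)$ by the cube degree gives a spectral sequence with $E_2=H(\beta)$. Its differential on this page is Rasmussen's $d_{-1}$ \cite{Ras}. It raises the cube degree by two and lowers the $\theta$-degree by one.

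\begin{lem}\label{lem:R1}
On $H(\beta)$, the operator $d_{-1}$ commutes with $\partial_x$, $\partial_\theta$, $d_N$, $L_{N-1}$, and with multiplication by $x_i$ and $\theta_i$.
\end{lem}

\begin{proof}
Each of these lifts to an operator on $\sK(T)$ commuting with $\delta$ and $d_v$. For $x_i,\theta_i$ we use multiplication by $x_i,\theta_i'$. For the others, let $h_k=(x_i^{k+1}-x_i'^{\,k+1})/(x_i-x_i')$, regarded as a polynomial. For $N\ge0$ we use
\[
\frac1{N+1}\sum_i h_N\,\partial_{\theta_i'}\qquad\text{and}\qquad
\sum_i x_i^N\partial_{x_i}-\sum_ih_{N-1}\,\theta_i'\partial_{\theta_i'},
\]
where $\partial_{x_i}$ acts entrywise.
\end{proof}

The first lift shows that $d_N$ is the first differential in Rasmussen's spectral sequence to $\gll_N$-homology; see also \cite[Section 3]{BGHW}. The second shows that the $L_{N-1}$ act by the construction of \cite{KR16}, for one choice of twist.

From now on, suppose that $\beta$ closes to a knot $K$. A gallery of $T$ is a choice of which crossings are crossed. On a gallery, the variable of each edge of the diagram equals some $x_i$. For $G\in\CC[x,\theta]$, the \emph{value of $G$ on this edge} is then $G(x_i,\theta_i)$. Multiplication by this value preserves $\sH(T)$, because it is the bracket of $G\partial_x$ with the edge variable.

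At a crossing $c$, label the four edges by compass directions, and put
\[
p_c=x_{SW}-x_{NW},\qquad r_c=x_{SW}-x_{NE},\qquad \ell_c=x_{SW}+x_{SE}-x_{NW}-x_{NE}.
\]
Let $\iota_c$ be the odd constant matrix which reverses the component of $d_v$ at $c$ on galleries uncrossed at $c$, and vanishes on the others. The $\iota_c$ anticommute and square to zero, and $[d_v,\iota_c]$ is the projection to galleries uncrossed at $c$. The product $\xi_c=r_c\iota_c$ is a bimodule map, the usual dot-sliding homotopy.

Travel along $K$ from a base edge and number the passages through crossings. Let $\iota_k$ denote $\iota_c$ for the crossing $c$ of the $k$th passage. Let $\Delta_kG$ be the value of $G$ just after this passage minus its value just before. It vanishes on galleries crossed at $c$, and it takes opposite values for the two passages through $c$. The operator $\iota_k\Delta_kG=\pm[G\partial_x,\xi_c]$ preserves $\sH(T)$, and
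\begin{equation}\label{eq:slide}
[d_v,\iota_k\Delta_kG]=\Delta_kG,\qquad \sum_k\iota_k\Delta_kG=0 .
\end{equation}
Hence all edges define the same $\CC[x,\theta]$-module structure on $H(\beta)$.

Let $\overline\sH(T)$ be the joint kernel of $\partial_x$ and $\partial_\theta$ in $\sH(T)$. Since $[\partial_x,x_1]=[\partial_\theta,\theta_1]=1$ and $\partial_x$ is locally nilpotent, we have $\sH(T)=\overline\sH(T)\otimes\CC[x_1,\theta_1]$. Thus
\[
\Hr(K):=H(\beta)/(x,\theta)H(\beta)\cong H(\overline\sH(T),d_v)
\]
is the reduced homology. It is finite-dimensional \cite{Ras}.

\begin{dfn}
Let $\nu=\frac12(n-1-\operatorname{writhe}\beta)$. The $\W_+$-action on $\Hr(K)$ is the induced one, twisted by $\nu$ times the supertrace of the linear part. Thus $\bh$ acts by $x\partial_x+\nu$ and $\bz$ by $\theta\partial_\theta-\nu$. The $q$- and $a$-degrees are the eigenvalues of $2\bh$ and $2\bz$. The $t$-degree is the $\theta$-degree minus the cube degree.
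\end{dfn}

These are the gradings of \cite{DGR}. By Lemma \ref{lem:R1}, $d_{-1}$ descends to $\Hr(K)$, has weight $(-1,-1)$, and satisfies (R1).

\subsection{Invariance}

\begin{thm}\label{thm:inv}
The graded $\W_+$-module $\Hr(K)$, together with $d_{-1}$, is a knot invariant up to isomorphism.
\end{thm}

\begin{proof}
Each isomorphism below is induced by maps of double complexes, and so commutes with $d_{-1}$. We check compatibility with $\W$.

\emph{Braid relations.} Let $T,T'$ come from two words for the same braid, and let $\phi\colon T\to T'$ be a homogeneous homotopy equivalence \cite{Rou}. We claim that $L\cdot\phi\in\sE(T,T')$ is null-homotopic for all $L\in\W$. Since $T$ is invertible, the homology of $\sE(T,T')$ is isomorphic to $R\otimes\Lambda$, which is torsion-free. So we may work over $Q$.

Over $Q$, each gallery spans a subcomplex of $T$, contracted by $\iota_c$ for any uncrossed $c$. It therefore suffices to show that the entry $\phi_0$ of $\phi$ between the two totally crossed galleries is constant. Projection to the crossed gallery identifies the homology of the complex of bimodules for $\sigma_s^{\pm1}$ with $\alpha_s^{\pm1}R$. Hence the homology of $T$ is $\prod_{i<j}(x_i-x_j)^{n_{ij}}R$, where $n_{ij}$ is the signed number of crossings between the strands starting at $i$ and $j$. These numbers are the same for $T'$. So $\phi_0$ is a unit of $R$.

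\emph{Conjugation.} Up to a shift, $\sK(M\otimes M')$ and $\sK(M'\otimes M)$ both compute the derived tensor product of $M$ and $M'$ over $R\otimes R$. The resulting isomorphism on $\sH$ is natural, so it can be computed gallery by gallery. For $M=R_w$ and $M'=R_{w^{-1}}$ it permutes the pairs $(x_i,\theta_i)$, up to an overall sign. This commutes with $\W$.

\emph{Stabilization.} Let $M$ be a lattice on $n$ strands, and put
\[
s=(n\ n+1),\qquad \gamma=(\theta_n-\theta_{n+1})/\alpha_s .
\]
The differential of $\sK(M\otimes B_s)$ is the sum of the differential of $\sK(M)$ and $(\theta_{n+1}'-\theta_n')(x_{n+1}'-x_{n+1})$. Multiplication by $x_{n+1}'-x_{n+1}$ on $B_s$ is a split map of left modules. Its kernel is generated by $(\alpha_s,0)$ and its cokernel by $(1,1)$. Hence $\sH(M\otimes B_s)=\alpha_s\,\sH(M)[x_{n+1},\gamma]$.

The positive and negative stabilizations thus replace $\sH(M)$ by the inclusions
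\[
\alpha_s\sH(M)[x_{n+1},\gamma]\subset\sH(M)[x_{n+1},\theta_{n+1}]
\quad\text{and}\quad
\sH(M)[x_{n+1},\theta_{n+1}]\subset\sH(M)[x_{n+1},\gamma].
\]
Their cokernels are $\sH(M)$ and $\gamma\,\sH(M)$. So $v\mapsto v$ and $v\mapsto\gamma v$ induce isomorphisms on homology, of $t$-degree zero. The first is $\W$-equivariant, and $\nu$ does not change. Modulo $(x,\theta)$, the second twists the action of $\W_+$ by the character of $\gamma$, which is $-1$ on $x\partial_x$ and $1$ on $\theta\partial_\theta$. This is compensated by the increase of $\nu$ by one.
\end{proof}

\section{The Lefschetz operator}\label{sec:F}

\subsection{Iterated sums}
For $G_1,\dots,G_j\in\CC[x,\theta]$, define an operator on $\sH(T)$ by
\[
\Phi(G_1,\dots,G_j)=\sum_{k_1<\dots<k_j}\iota_{k_1}\cdots\iota_{k_j}\,\Delta_{k_1}G_1\cdots\Delta_{k_j}G_j,
\]
and put $\bF=\frac12\Phi(x,x)$. These are discrete iterated integrals along $K$. The formula for $\bF$ is modelled on the quadratic tautological class of \cite{GHM} and on Sano's operator \cite{Sano}.

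\begin{lem}\label{lem:R2}
The operator $\bF$ is a chain map. It descends to $\Hr(K)$, has weight $(2,0)$, and satisfies \textup{(R2)}.
\end{lem}

\begin{proof}
Write $G^*$ for the value of $G$ on the base edge. Using \eqref{eq:slide} and summing telescoping series, we find
\begin{align*}
[d_v,\Phi(G_1,G_2)]&=\Phi(G_1G_2)\pm G_1^*\Phi(G_2)-\Phi(G_1)G_2^*=0,\\
[d_v,\Phi(G_1,G_2,G_3)]&=\Phi(G_1G_2,G_3)-\Phi(G_1,G_2G_3)\\
&\qquad-G_1^*\Phi(G_2,G_3)+\Phi(G_1,G_2)G_3^* .
\end{align*}
In particular $\bF$ is a chain map. Its matrix entries are translation-invariant quadratic polynomials in the $x_i$. So it has weight $(2,0)$ and commutes with $x_i$, $\theta_i$, $\partial_x$, $\partial_\theta$, $d_N$ and $J_g$.

The Lie superalgebra $\W$ acts on $\Phi(G_1,G_2)$ through $G_1\otimes G_2$. All the operators $\Phi$ commute with one another, so $[\bF,[\bF,\bb]]=0$. Finally,
\[
2[\bb,[\bb_g,\bF]]=\Phi(\theta,g\theta)-\Phi(g\theta,\theta).
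\]
Apply the second identity above to $(\theta,\theta,g)$ and to $(g,\theta,\theta)$. Since $\theta^2=0$ and $g(0)=0$, both terms send $H(\beta)$ into $(x,\theta)H(\beta)$.
\end{proof}

\subsection{A model with one factor for each crossing}
To prove (R3) we use the Koszul complexes of \cite{KR08,Ras}. We may assume $n\ge2$.

For a crossing $c$, let $C_c$ be the free module over $\CC[p,r]=\CC[p_c,r_c]$ with odd generators $e_0,f_1$ and even generators $e_1,f_0$. Operators are specified below by their nonzero values on generators. Define
\begin{align*}
\delta&\colon e_1\mapsto pre_0,\ f_1\mapsto pf_0, & u&\colon e_0\mapsto f_0,\ e_1\mapsto-rf_1,\\
\kappa&\colon e_0\mapsto e_1,\ f_0\mapsto rf_1, & u^*&\colon f_0\mapsto re_0,\ f_1\mapsto-e_1 .
\end{align*}
The remaining operators depend on the sign of $c$. The last column lists the eigenvalues of a diagonal operator $\deg$ on $e_0,e_1,f_0,f_1$.
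\[
\begin{array}{c|cccccc}
 & d_v & \xi & \sigma & \zeta & \lambda & \deg\\ \hline
+ & u & u^* & f_0\mapsto e_1 & f_1\mapsto-e_0 & f_0\mapsto e_0 & -1,\,1,\,-1,\,0\\
- & u^* & u & e_0\mapsto f_1 & e_1\mapsto-f_0 & e_1\mapsto2f_1 & 0,\,2,\,1,\,2
\end{array}
\]
Put $D=\delta+d_v$, and let $\partial_pD$ and $\partial_rD$ be the derivatives of its matrix. Evaluation on the four generators gives
\begin{equation}\label{eq:localid}
\begin{gathered}
[\delta,\kappa]=pr,\qquad [\kappa,\zeta]=\xi,\qquad [D,\xi]=r,\qquad [D,\sigma]=p\xi-\kappa,\\
[D,\zeta]=-\partial_pD,\qquad [D,\lambda]=\xi\,\partial_rD-p\zeta-\deg .
\end{gathered}
\end{equation}

Tensor $C_c$ with the Koszul complex of $\ell_c$, whose generator we call $\epsilon_c$, over the ring of edge variables. Then the $e_i$ give a free resolution of $B_s$ and the $f_i$ give one of $R$. The operators $d_v$ and $\xi$ lift the bimodule maps with the same names. Let $\widetilde T$ be the tensor product of these resolutions along the open braid. There are maps of double complexes
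\[
\sK(T)\longleftarrow\sK(\widetilde T)\longrightarrow\widetilde T/(x_i-x_i'),
\]
given by the augmentation and by the coefficient of $\theta_1'\cdots\theta_n'$. Both are isomorphisms on $\delta$-homology, so they identify the spectral sequences.

We translate three operators to the model on the right. First, $\sum\partial_{\theta_i'}+\sum\epsilon_c$ commutes with the differentials of $\sK(\widetilde T)$. So $\partial_\theta$ corresponds to multiplication by $\epsilon=\sum\epsilon_c$. Second,
\begin{equation}\label{eq:potential}
\tfrac12(x_{SW}^2+x_{SE}^2-x_{NW}^2-x_{NE}^2)\equiv p_cr_c \pmod{\ell_c},
\end{equation}
so in the same way $d_1$ corresponds to $\sum\kappa_c$ plus multiples of the $\epsilon_c$.

Third, $\zeta_c$ induces $[\bb,\xi_c]$. Indeed, both are given by classes in $\sE^1$ between $R$ and $B_s$ of the lowest possible degree. By \eqref{eq:rankone} these classes form a one-dimensional space. Both have bracket $\xi_c$ with $d_1$: the first by \eqref{eq:localid}, and the second because $[d_1,\bb]=x\partial_x+\theta\partial_\theta$.

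In the closed diagram the only linear relation among the $\ell_c$ is $\sum\ell_c=0$. If there are $m$ crossings, the differences of edge variables therefore span a space of dimension $(2m-1)-(m-1)=m$ modulo the $\ell_c$. The $r_c$ span this space because $K$ is connected, so they form a basis. Write
\[
p_c=\sum_{c'}\omega_{cc'}r_{c'} .
\]
Summing \eqref{eq:potential} gives $\sum p_cr_c=0$, so $\omega$ is antisymmetric.

Let $C=\bigotimes_cC_c$, formed over $\CC[r_1,\dots,r_m]$ with this substitution. Eliminating the $\ell_c$ reduces the closed model to $C\otimes\CC[x_1,\epsilon]$, with $\epsilon$ odd. The joint kernel of $\partial_x$ and $\epsilon$ is $C\epsilon$. Hence the spectral sequence of $(C,D)$ has $E_1=\overline\sH(T)$ and $E_2=\Hr(K)$, and $d_1$ is induced by $\sum\kappa_c$.

In $\Phi(x,x)$ we have $\iota_k\Delta_kx=\xi_c$ for the passage entering $c$ from the southeast, and $-\xi_c$ for the other one. Collect the terms by their later passage and use $x_{SE}-x_{SW}=-p_c-r_c$. This yields
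\begin{equation}\label{eq:Fomega}
\bF=\frac12\sum_{c,c'}\omega_{cc'}\xi_c\xi_{c'},\qquad
[\bF,\bb]=-\sum_{c,c'}\omega_{cc'}\zeta_c\xi_{c'} .
\end{equation}

\begin{prop}\label{prop:R3}
The relations \textup{(R3)} hold on $\Hr(K)$.
\end{prop}

\begin{proof}
Let $\Psi=\Psi_2+\Psi_1$ be an operator on $C$, where $\Psi_i$ lowers the cube degree by $i$. Suppose that $[D,\Psi]=Y$ preserves the cube degree. We claim that $[d_{-1},\Psi_2]=Y$ on $E_2$. Represent a class by $v=v_0+v_1$, with $v_0$ and $v_1$ in cube degrees $j$ and $j+1$, such that $Dv=d_vv_1$. Then $\Psi v$ has leading term $\Psi_2v_0$. Moreover $D\Psi v=Yv\pm\Psi Dv$ lies in degrees at least $j$, with degree $j$ term $Yv_0\pm\Psi_2d_vv_1$. This proves the claim.

By \eqref{eq:localid} and \eqref{eq:Fomega}, $[D,\bF]=-\sum p_c\xi_c$. Hence
\[
\Bigl[D,\ \bF+\sum_c\sigma_c\Bigr]=-\sum_c\kappa_c ,
\]
which gives $[\bF,d_{-1}]=d_1$.

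Let $\partial_c=\partial/\partial r_c$. Then $[\partial_{c'},D]=\partial_rD_{c'}+\sum_c\omega_{cc'}\partial_pD_c$, and \eqref{eq:localid} gives
\begin{align*}
\Bigl[D,\sum_c\xi_c\partial_c\Bigr]&=\sum_c\bigl(r_c\partial_c+\xi_c\,\partial_rD_c\bigr)+\sum_{c,c'}\omega_{cc'}\xi_{c'}\,\partial_pD_c,\\
\Bigl[D,\sum_{c,c'}\omega_{cc'}\zeta_c\xi_{c'}\Bigr]&=\sum_cp_c\zeta_c+\sum_{c,c'}\omega_{cc'}\xi_{c'}\,\partial_pD_c .
\end{align*}
Therefore
\[
\Bigl[D,\ -\sum_{c,c'}\omega_{cc'}\zeta_c\xi_{c'}+\sum_c(\xi_c\partial_c-\lambda_c)\Bigr]=\sum_c(r_c\partial_c+\deg_c)=:Y,
\]
and so $[d_{-1},[\bF,\bb]]=Y$.

It remains to identify $Y$. At each vertex of the cube, both $Y$ and $\bh-\bz$ measure the internal degree up to a constant. Both commute with $d_v$, which is nonzero on every edge of the cube, so their difference is a single constant. Evaluate on the class $1\in\sH(R)$ of the oriented resolution. It has top degree in Hochschild homology, so it is a constant combination of products of $n$ Koszul generators. One of these is $\epsilon$, and the other $n-1$ are of type $f_1$. Thus $Y$ acts on it by $n-1-\operatorname{writhe}\beta=2\nu$, as does $\bh-\bz$.
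\end{proof}

\section{The last relation}\label{sec:last}

We have not lifted $\bb$ and $J_g$ to $\sK(T)$, so (R4) needs a different method. We write $d_{-1}$ as the boundary of an operator with poles, and study these poles in codimensions one and two. Fix $f,g\in\CC[x]$ and put
\[
\Theta=\ad J_f\circ\ad J_g\circ\ad\bb .
\]

\subsection{Polar parts}
Let $\DD=\DD(M,M')$ be the free $R$-module of differential operators from $\sH(M)$ to $\sH(M')$. We write $\DD_Q$ and $\DD_\pp$ for its localizations. Brackets with $\W$ preserve these spaces. An element defined over $Q$ is called \emph{regular} if it is defined over $R$. Everything in this subsection applies equally to admissible lattices over $R_\pp$.

Since $\sH(M)$ is free, we can choose an $R$-linear \emph{section} $v\mapsto\tilde v$, where $\tilde v\in\sK(M)$ is a cocycle with balanced part $v$. There is then an $R$-linear map $\tau\colon\sH(M)\to\sK(M)_Q$, with values having no balanced part, such that
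\[
\tilde v=v+\delta\tau(v).
\]
It is unique up to coboundaries. Note that the cohomology of $\sK(M)_Q/\sK(M)$ is $\sH(M)_Q/\sH(M)$.

Let $\phi\in\sE^i(M,M')$ with $i\in\{0,1\}$. Choose a regular cocycle $\tilde\phi=\phi+\delta\psi$, with $\psi=0$ if $i=0$. The cochain
\begin{equation}\label{eq:pol}
\psi v+(-1)^i\tilde\phi\,\tau(v)-\tau(\phi v)
\end{equation}
has regular coboundary $\tilde\phi\tilde v-\widetilde{\phi v}$. We denote its class in $\sH(M')_Q/\sH(M')$ by $\pol(\phi)v$. This defines an $R$-linear element $\pol(\phi)\in\DD_Q/\DD$.

Explicitly, the coboundary of \eqref{eq:pol} equals $\delta w$ for a regular cochain $w$. If \eqref{eq:pol} has no balanced part, which is always so for $i=0$, then
\begin{equation}\label{eq:bound}
\pol(\phi)v=-(\text{balanced part of }w).
\end{equation}

For $i=1$, the element $\psi$ is unique up to adding a regular $\psi_1$ and an element of $\sE^0_Q$. Adding $\psi_1$ changes \eqref{eq:pol} by $\psi_1\tilde v-\delta(\psi_1\tau(v))$, whose class is zero. So $\pol(\phi)$ is well defined modulo $\sE^0_Q$. With this understood, \eqref{eq:pol} directly gives the following two properties.
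\begin{itemize}
\item For compositions of degree at most one,
\[
\pol(\phi\phi')=\pol(\phi)\phi'+(-1)^{|\phi|}\phi\pol(\phi').
\]
\item A change of sections changes $\tau$ by a cocycle of $\sK_Q/\sK$. If $k\in\DD_Q/\DD$ is its class, then $\pol(\phi)$ changes by $-[k,\phi]$.
\end{itemize}

For a bimodule map $\phi$, define
\[
\chi(\phi)=\ad J_f\,\ad J_g\bigl([\bb,\pol(\phi)]+\pol(\bb\cdot\phi)\bigr)\in\DD_Q/\DD .
\]
This is well defined because $J_g$ commutes with $\sE^0_Q$. The expression in parentheses is the bracket of two odd derivations. Hence
\begin{equation}\label{eq:derivation}
\chi(\phi\phi')=\chi(\phi)\phi'+\phi\chi(\phi'),
\end{equation}
and a change of sections changes $\chi(\phi)$ by $-[\Theta k,\phi]$. We will show that the derivation $\chi$ is inner.

\subsection{Codimension one}
Work over $R_\qq$ with $\qq=(\alpha)$, and again write $\alpha=x_1-x_2$ and $t=(1\,2)$. Put $\theta_\alpha=\theta_1-\theta_2$. Let $x_\perp$ range over $x_1+x_2,x_3,\dots,x_n$, and let $\theta_\perp$ range over the corresponding odd variables. In these coordinates $\bb=\theta_\alpha\partial_\alpha+\sum\theta_\perp\partial_\perp$.

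The complexes $\sK(R)$ and $\sK(B_t)$ are obtained from complexes over $\CC[\alpha,\theta_\alpha]$ by adjoining the $x_\perp$ and $\theta_\perp$. The \emph{standard section} is the identity for $R$. For $B_t$ it is given by $\alpha\mapsto(\alpha,0)$ and $\theta_\alpha\mapsto(1,1)(\theta_1'-\theta_2')$, extended linearly over $R_\qq$ and the $\theta_\perp$.

\begin{lem}\label{lem:codim1}
For the standard sections, $\chi(\phi)=0$ for every bimodule map $\phi$ whose source and target are among $R_\qq$ and $(B_t)_\qq$.
\end{lem}

\begin{proof}
The operator $\pol(\phi)$ lowers the $\theta$-degree and does not involve the $\theta_\perp$. By \eqref{eq:bound} it is represented by $h\,\partial_{\theta_\alpha}$ with $h\in R_\qq$.

The map $\phi$ is an $R_\qq$-linear combination of maps defined over $\CC[\alpha]$, so $[\partial_\perp,\pol(\phi)]=\pol(\partial_\perp\phi)$. We also have $\pol(\theta_\perp\phi)=-\theta_\perp\pol(\phi)$. Hence the terms $\theta_\perp\partial_\perp$ of $\bb$ contribute zero to $\chi(\phi)$. What remains is the image under $\ad J_f\ad J_g$ of
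\[
h\,\partial_\alpha+(\partial_\alpha h)\,\theta_\alpha\partial_{\theta_\alpha}+\pol(\theta_\alpha\partial_\alpha\phi).
\]

The matrix $\theta_\alpha\partial_\alpha\phi$ has entries in $R_\qq(\theta_1'-\theta_2')$. If its target is $R_\qq$, it is already a regular cocycle. Otherwise it becomes one after inserting an entry in the row of the crossed gallery, because for $h_1,h_2\in R_\qq$ the matrices
\[
\begin{pmatrix}h_1\\ h_1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}h_1&0\\ h_1-h_2&h_2\end{pmatrix}
\]
map $R_\qq$ and $(B_t)_\qq$, respectively, into $(B_t)_\qq$. With this choice, \eqref{eq:pol} has no balanced part. By \eqref{eq:bound}, $\pol(\theta_\alpha\partial_\alpha\phi)$ sends $\alpha$ into $R_\qq$ and $\theta_\alpha$ into $R_\qq\theta_\alpha$. It does not involve the $\theta_\perp$.

The displayed operator therefore has the form $h\,\partial_\alpha+h'+h''\theta_\alpha\partial_{\theta_\alpha}$ with $h',h''\in\alpha^{-1}R_\qq$. The first two terms are killed by $\ad J_f\ad J_g$. The third is sent to
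\[
-\tfrac12h''\,\bigl(f(x_1)-f(x_2)\bigr)\bigl(g(x_1)-g(x_2)\bigr)\,(\theta_1\partial_{\theta_2}+\theta_2\partial_{\theta_1}).
\]
This maps $O$ into $\alpha O$. It is regular because $\alpha O\subset\sH_\qq\subset O$ for both lattices, by \eqref{eq:rankone}.
\end{proof}

Now let $M$ be any admissible lattice over $R_\qq$ with any section. By Lemma \ref{lem:local}, it is isomorphic to a direct sum of copies of $R_\qq$, copies of $(B_t)_\qq$, and lattices with no closed gallery. The latter have $\sH=0$. Give the first two types their standard sections, and let $i_j$ and $\pi_j$ be the inclusions and projections. Put
\[
\mu_\qq(M)=\sum_j\chi(i_j)\pi_j\in\DD_Q/\DD_\qq .
\]
For a bimodule map $\phi\colon M\to M'$, apply \eqref{eq:derivation} to $\phi i_j=\sum_l i_l'(\pi_l'\phi i_j)$. Lemma \ref{lem:codim1} gives
\begin{equation}\label{eq:inner}
\chi(\phi)=\mu_\qq(M')\phi-\phi\,\mu_\qq(M)\qquad\text{in }\DD_Q/\DD_\qq .
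\end{equation}
In particular, $\mu_\qq(M)$ does not depend on the decomposition.

If $\qq$ has height one and contains no root, then $\tau$ and $\psi$ can be chosen over $R_\qq$. In that case \eqref{eq:inner} holds with $\mu_\qq=0$.

\subsection{Codimension two}

\begin{lem}\label{lem:codim2}
Let $M$ be a Bott--Samelson lattice with a section over $R$. There is an operator $\mu(M)\in\DD_Q$ whose image in $\DD_Q/\DD_\qq$ is $\mu_\qq(M)$ for every prime $\qq$ of height one.
\end{lem}

\begin{proof}
The Cousin complex
\[
Q\longrightarrow\bigoplus_{\operatorname{ht}\qq=1}Q/R_\qq\longrightarrow\bigoplus_{\operatorname{ht}\pp=2}H^2_\pp(R_\pp)
\]
is exact \cite[Chapter IV]{Har}. So we must show, for each $\pp$ of height two, that the image $\ob(M)\in H^2_\pp(R_\pp)\otimes_R\DD$ of the family $(\mu_\qq(M))_{\qq\subset\pp}$ vanishes.

The class $\ob$ is defined for all admissible lattices over $R_\pp$ equipped with a section. For a bimodule map over $R_\pp$, the left sides of \eqref{eq:inner} come from a single element of $\DD_Q$. Hence $\ob$ commutes with all bimodule maps. In particular it does not depend on the section, and it suffices to prove its vanishing on the summands of $M_\pp$.

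By Lemma \ref{lem:local}(1), the summands with $\sH\ne0$ are localizations of indecomposable Soergel bimodules $N$ for $S_\pp$, a group of rank at most two. These are the products of distinct $B_t$ for simple reflections $t$ of $S_\pp$, together with $R\otimes_{R^{S_\pp}}R$ when $S_\pp\cong S_3$ \cite{Soe}. We regard the last one as a lattice with one gallery for each element of $S_\pp$. All of these satisfy Lemma \ref{lem:local}(2).

At $\qq=(\alpha_t)$, the galleries of $N$ with endpoint $1$ or $t$ form a single summand $R_\qq$ or $(B_t)_\qq$. Therefore
\[
\mu_\qq(N)=-\Theta k_\qq,
\]
where $k_\qq$ measures the change from the standard section of this summand to the chosen section of $N$.

If $S_\pp$ is abelian, choose the tensor product of the standard sections. Then every $k_\qq$ vanishes, and so does $\ob(N)$.

Otherwise we may number the variables so that $S_\pp$ permutes $1,2,3$. For $i\le3$, write $x_i=\bar x+u_i$ and $\theta_i=\bar\theta+\vartheta_i$, with $\sum u_i=\sum\vartheta_i=0$. The complex $\sK(N)$ and the standard sections are obtained from ones in the variables $u,\vartheta$ by adjoining the remaining variables. Choose a homogeneous section of this form. Then the $k_\qq$ involve only $u$ and $\vartheta$, and have $u$-degree $-1$. Hence $[\bb,k_\qq]$ involves only $u$ and $\vartheta$, has $u$-degree $-2$, and preserves the $\vartheta$-degree.

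Now write
\[
J_g=g(\bar x)\sum_{i\le3}\theta_i\partial_{\theta_i}+\sum_{i>3}g(x_i)\theta_i\partial_{\theta_i}+\sum_{i\le3}\bigl(g(x_i)-g(\bar x)\bigr)\theta_i\partial_{\theta_i}.
\]
The first two sums commute with $[\bb,k_\qq]$, and the last has positive $u$-degree. It follows that all homogeneous components of $\ob(N)$ have $u$-degree at least $0$. They change the $\vartheta$-degree by at most one, since they preserve the total degree in $\bar\theta$ and $\vartheta$.

In the variables $u,u'$, the bimodule $N$ is a complete intersection, defined by two equations vanishing on the diagonal. Its Hochschild homology is therefore the exterior algebra over $\CC[u]$ on their differentials. So $\sH(N)$ has a basis obtained by contracting these differentials into $\vartheta_1\vartheta_2$. The $u$-degrees of the basis vectors are as follows.
\[
\begin{array}{c|c|ccc}
N & \text{degrees of equations} & \vartheta\text{-degree }0 & \vartheta\text{-degree }1 & \vartheta\text{-degree }2\\ \hline
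R & 1,1 & 0 & 0,0 & 0\\
B_t & 1,2 & 1 & 0,1 & 0\\
B_t\otimes B_{t'} & 2,2 & 2 & 1,1 & 0\\
R\otimes_{R^{S_3}}R & 2,3 & 3 & 1,2 & 0
\end{array}
\]

The module $H^2_{(u)}(\CC[u])$ lives in degrees at most $-2$, and its part of degree $-2$ is the sign representation of $S_3$. A nonzero matrix entry of $\ob(N)$ must therefore go from one basis vector to another whose degree is larger by at least two. The two vectors must lie in the same column of the table or in adjacent ones. This is impossible in the first three rows.

In the last row the gap is at most two, so any entry is an operator of order zero whose coefficient lies in the sign representation. But $S_3$ acts on $N$ diagonally. This action permutes the standard sections and commutes with $\W$, so $\ob(N)$ is invariant. All four basis vectors transform by the sign character, so the matrix entries are invariant too. Hence they vanish.
\end{proof}

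\begin{prop}\label{prop:R4}
The relation \textup{(R4)} holds on $H(\beta)$, and hence on $\Hr(K)$.
\end{prop}

\begin{proof}
Choose sections for the terms of $T$, and let $\Pi\in\DD_Q$ be an $R$-linear representative of $\pol(d_v)$. Since $\pol$ is a derivation and $d_v^2=0$, the operator $[d_v,\Pi]$ is regular.

If $d_vv=0$, then $d_v\tilde v=\delta w$ with $w$ regular, and $d_{-1}[v]$ is represented by $-d_vw$. By \eqref{eq:bound}, $\Pi v$ is the balanced part of $\pm w$ modulo $\sH(T)$. So $[d_v,\Pi]$ induces $\pm d_{-1}$.

Since $\bb\cdot d_v=0$, the operator $\Theta\Pi$ represents $\chi(d_v)$. By \eqref{eq:inner} and Lemma \ref{lem:codim2}, we have $\Theta\Pi=[\mu,d_v]+\Xi$, where $\Xi$ lies in every $\DD_\qq$ and hence in $\DD$. Therefore
\[
\Theta[d_v,\Pi]=-[d_v,\Theta\Pi]=-[d_v,\Xi]
\]
is null-homotopic on $\sH(T)$.
\end{proof}

\begin{thm}\label{thm:main}
For every knot $K$, the action of $\W_+$ on $\Hr(K)$ extends to a representation $\rho$ of $\Ham$ with $\rho(y\eta)=d_{-1}$ and $\rho(-x^2/2)=\bF$. The monomial $x^iy^j\theta^k\eta^l$ acts with degree
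\[
a^{2(k-l)}\,q^{2(i-j)}\,t^{2-2j+k-3l}.
\]
The isomorphism class of this graded representation is a knot invariant.
\end{thm}

\begin{proof}
The hypotheses of Proposition \ref{prop:recog} are supplied by Lemmas \ref{lem:R1} and \ref{lem:R2} and Propositions \ref{prop:R3} and \ref{prop:R4}. The degree formula is additive under brackets. It holds for $d_N$, $d_{-1}$, $\bb$ and $\bF$, which generate the action. Invariance follows from Theorem \ref{thm:inv} and the last sentence of Proposition \ref{prop:recog}.
\end{proof}

\section{Specializations}\label{sec:special}

\subsection{The superpolynomial}
Dunfield, Gukov and Rasmussen \cite{DGR} described the superpolynomial of a thin knot as a sawtooth plus a sum of squares. These two shapes are the characters of simple $\osp(2|2)$-modules, and the description extends to all knots.

\begin{cor}\label{cor:super}
Each diagonal of $\Hr(K)$ is an $\osp(2|2)$-module. The superpolynomial of any knot has the form
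\[
\sum_{i,k\in\ZZ}m_{ik}\,t^iZ_k+\square\sum_{i,j\in\ZZ,\ k\ge1}n_{ijk}\,t^iA^j[k],
\]
with nonnegative integers $m_{ik}$ and $n_{ijk}$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, $P_k$ lowers $t-a-q/2$ by $k-2$. So $P_2$ preserves each diagonal. The Poincar\'e polynomial of the diagonal $t-a-q/2=i$ is $t^i$ times its character. Take a composition series and use the classification recalled in Section \ref{sec:lie}.
\end{proof}

\subsection{\texorpdfstring{The $\sll_1$ spectral sequence}{The sl(1) spectral sequence}}
It was conjectured in \cite{DGR} that $d_1$ and $d_{-1}$ have one-dimensional homology. Rasmussen \cite{Ras} showed that they are the first differentials of spectral sequences with one-dimensional limits. The subalgebra $\gll(1|1)$ spanned by $d_1,\bb,\bh,\bz$ confines all higher differentials to a line.

\begin{cor}\label{cor:d1}
For every knot, $d_1$ is exact in all degrees with $a+q\ne0$, and $d_{-1}$ is exact in all degrees with $a\ne q$.

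If $K$ is the closure of a positive braid and has genus $g$, then both differentials have one-dimensional homology. In this case the first sum in Corollary \ref{cor:super} can be taken to be the single term $t^{-g}Z_g$.
\end{cor}

\begin{proof}
The first claim follows from $[d_1,\bb]=\bh+\bz$ and $[d_{-1},[\bF,\bb]]=\bh-\bz$.

For a positive braid, the terms $M$ of $T$ consist of polynomial vectors. An element of $\sH(M)$ killed by $x\partial_x+\theta\partial_\theta$ is then an element of $M$ of degree zero which vanishes on all galleries that are not closed. The elements of degree zero are the multiples of $(1,\dots,1)$, so a nonzero one exists only for $M=R$.

Thus the kernel of $\bh+\bz$ on $\Hr(K)$ is spanned by the class $1$, of degree $a^{2g}q^{-2g}t^0$, where $g=-\nu$. By the $\sll_2$-symmetry, the kernel of $\bh-\bz$ is also one-dimensional. This gives the homology of $d_{\pm1}$. Finally, the kernel of $\bh+\bz$ has dimension one in a module with character $Z_k$, and even dimension in a Kac module. So exactly one composition factor is not a Kac module, and the degree of the class $1$ identifies it.
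\end{proof}

\subsection{Differentials and the Witt algebra}
The subalgebra $\bigoplus_{k\ge1}V_k\eta$ is abelian. For $N\ge1$, put $d_{-N}=\rho(y^N\eta)$, and put $d_0=\rho(xy\eta)$. The operators $d_N$ for $N\in\ZZ$ then square to zero and anticommute. For $N\ge1$ the degrees of $d_N$, $d_0$ and $d_{-N}$ are $a^{-2}q^{2N}t^{-1}$, $a^{-2}t^{-3}$ and $a^{-2}q^{-2N}t^{-1-2N}$, as in \cite{DGR}. The odd symmetries tie these differentials to the Witt action.

\begin{cor}\label{cor:vanish}
Let $N\ge1$. If $d_N\ne0$ on $\Hr(K)$, then $\rho$ is injective on $P_{N+1}$. If $d_N=0$, then $\rho$ vanishes on $P_k$ for all $k>N$. In particular, $d_N=0$ if and only if $L_{N-1}$ acts by zero.
\end{cor}

\begin{proof}
The $P_2$-module $P_{N+1}$ is simple by Lemma \ref{lem:kac}, and $[d_N,J_x]=d_{N+1}$.
\end{proof}

\section{Examples}\label{sec:ex}

The superpolynomials below are taken from \cite{DGR,Ras}.

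\subsection{Trefoil}
The superpolynomial is $a^2q^{-2}+a^2q^2t^2+a^4t^3=t^{-1}Z_1$. Let $v$ be the generator of degree $a^2q^{-2}$, and put $w=\bb\bF v$. Then $v,\bF v,w$ is a basis, with
\[
d_1w=2\bF v,\qquad d_{-1}w=2v .
\]
This is a three-dimensional simple module of $\sll(2|1)$. There is only one diagonal, so $P_k$ acts by zero for $k\ge3$.

\subsection{\texorpdfstring{The torus knot $T(3,4)$}{The torus knot T(3,4)}}
The superpolynomial is $t^{-3}Z_3+t^{-2}A^4\,\square$. The two diagonals are the seven-dimensional simple module with character $Z_3$ and the Kac module $K(0,3)$.

Here $d_2\ne0$ \cite{GM}, so $P_3$ maps the second diagonal nontrivially to the first. By Lemma \ref{lem:kac}, this map is determined by the action of $V_2\theta$ on the vector of degree $a^6t^4$, which generates $K(0,3)$. Hence $\rho(x^2\theta)$ sends that vector to a nonzero vector of degree $a^8q^4t^7$. The eleven-dimensional space $\Hr(T(3,4))$ is thus an indecomposable $\Ham$-module generated by one vector.

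\end{document}
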